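\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rmk}{Remark}[thm]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\lra}[1]{\langle #1\rangle}
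\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Complete timelike asymptotics]{Complete timelike asymptotic expansions for a scalar quasilinear wave equation satisfying the weak null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider global solutions to $g^{\alpha\beta}(u)\partial_\alpha\partial_\beta u=0$ in $\R^{1+3}$ with small $C_c^\infty$ data. The leading term of $u$ inside the light cone is known from work of Yu and of Luk, Oh and Yu. We prove an expansion to all orders, under one smallness condition that depends neither on the order nor on the number of derivatives. The expansion is a continuous superposition of homogeneous functions. Their degrees lie in the positive integer multiples of an interval that is read off from the scattering data. If the null condition fails, we show for every nonzero solution that the right endpoint of each multiple does occur, and that the exponent defining the region of validity is optimal.
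\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the late time behavior of solutions to the quasilinear wave equation
\begin{equation}\label{qwe}
g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=0\qquad\text{in }\R^{1+3}
\end{equation}
with initial data
\begin{equation}\label{init}
(u,u_t)|_{t=0}=(\eps u_0,\eps u_1),\qquad u_0,u_1\in C_c^\infty(\{|x|\le R\}),\quad 0<\eps\ll1.
\end{equation}
The matrix $(g^{\alpha\beta})$ is smooth and symmetric, equals $\mathrm{diag}(-1,1,1,1)$ at $u=0$, and is normalized by $g^{00}\equiv-1$. We write $r=|x|$, $\omega=x/r$, and
\[
G(\omega)=\frac{dg^{\alpha\beta}}{du}(0)\,\wh\omega_\alpha\wh\omega_\beta,\qquad \wh\omega=(-1,\omega).
\]
The null condition is the statement $G\equiv0$. By $Z^I$ we denote a product of $|I|$ of the vector fields $\pa_\alpha$, $S=t\pa_t+r\pa_r$, $\Omega_{ij}=x_i\pa_j-x_j\pa_i$, $\Omega_{0i}=x_i\pa_t+t\pa_i$.

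Yu \cite[Theorem 1]{Y3} proved that, for $r<t$ and $t$ large,
\begin{equation}\label{yu}
u(t,x)=\frac{\eps}{2\pi}\int_{\Sp}\wh A(x\cdot\theta-t,\theta)\,dS_\theta+O(\lra{t-r}^{-2}t^{C\eps}),
\end{equation}
where $\wh A$ is the scattering data of $u$. His theorem also covers $Z^Iu$, provided that $\eps$ is small depending on $I$. In this paper we extend \eqref{yu} to an expansion of infinite order. Let $[\la_-,\la_+]$ be the range of $\frac\eps2G\wh A$. Roughly speaking, we show that
\[
u\sim u_1+u_2+u_3+\cdots,
\]
where $u_k$ is a superposition of homogeneous functions whose degrees lie between $-k+k\la_-$ and $-k+k\la_+$. Each further term improves the remainder by the factor $t^{\la_+}/(t-r)$. This holds for one fixed $\eps$, at every order and with any number of derivatives.

\subsection{Background}
Small data global existence under the null condition is due to Klainerman \cite{Kl} and Christodoulou \cite{Ch}. In general \eqref{qwe} satisfies only the weak null condition of Lindblad and Rodnianski \cite{LR}. After the special cases in \cite{L92,Al}, Lindblad \cite{L08} proved that \eqref{qwe}--\eqref{init} has a global smooth solution for small $\eps$. We use his estimates in the form recorded in \cite[Section 3.1]{Y3}: for each $N$, if $\eps$ is small depending on $N$, then
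\begin{equation}\label{lind}
|\pa u|\le C\eps\lra t^{-1},\qquad \sum_{|I|\le N}|Z^Iu|\le C_N\eps\lra t^{-1+C_N\eps}.
\end{equation}
We need \eqref{lind} for a single value of $N$.

\subsection{Modified scattering and earlier results}\label{sec:scat}
The behavior of $u$ near the light cone was described by Deng and Pusateri \cite{DP} and by Yu \cite{Y1,Y2}. We recall the definition of $\wh A$ from \cite{Y2}; see \cite[Sections 3.2--3.4]{Y3}. Fix $\delta\in(0,1)$. For small $\eps$ there is a $C^2$ solution $q$ of $g^{\alpha\beta}(u)q_\alpha q_\beta=0$, defined at least for $r\ge3t/4$ and $t$ large. It equals $r-t$ for $r-t\ge R$, and $|Zq|\lesssim\lra{r-t}t^{C\eps}$. There are $C^1$ functions $A=O(\lra q^{-1+C\eps})$ and $A_1\in[-3,-1]$ on $\R\times\Sp$, with $(A,A_1)=(0,-2)$ for $q\ge R$, such that
\begin{equation}\label{scat}
\begin{aligned}
ru_t&=-\eps A(q,\omega)+O(t^{-1+C\eps}),\\
q_t-q_r&=A_1(q,\omega)\exp\big(-\tfrac12G(\omega)A(q,\omega)(\eps\ln t-\delta)\big)+O(t^{-1+C\eps}).
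\end{aligned}
\end{equation}
The scattering data is defined by $\wh A(\Phi(q,\omega),\omega)=A(q,\omega)$, where $\Phi_q=-2/A_1$ and $\Phi=q$ for $q\ge R$.

The work closest to ours, besides \cite{Y3}, is that of Luk, Oh and Yu \cite{LOY}. They approximate $u$ by a free wave that is an explicit continuous superposition of decay rates. For fixed $\eps$, their error is $O(t^{-1+C\eps}\lra{t-r}^{-1/2+\eta})$ for each $\eta>0$. As in \cite{Y3}, only the leading term is obtained, and the admissible $\eps$ shrinks as derivatives are added.

For other wave equations, late time tails and expansions with a discrete set of exponents can be found in \cite{BVW,HV,LO,LX}. The description of a continuum of exponents by a functional in the exponent goes back to the continuous asymptotics of Schulze \cite{Sc} in elliptic theory.

\subsection{The main theorems}
Set
\begin{gather*}
\la_+=\max\tfrac\eps2G\wh A,\qquad \la_-=\min\tfrac\eps2G\wh A,\qquad \Lambda=[\la_-,\la_+],\\
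\cI_k=k(\Lambda-1),\qquad z_k=\max\cI_k=-k+k\la_+,\qquad \Sigma=\bigcup_{k\ge1}\cI_k.
\end{gather*}
Then $-C\eps\le\la_-\le0\le\la_+\le C\eps$, and $\Sigma$ is the additive semigroup generated by $\Lambda-1$. We call $\cI_k$ the $k$-th \emph{band}.

\begin{thm}\label{T1}
Fix the data in \eqref{init} and $\delta\in(0,1)$. There is $\eps_0>0$ such that the following holds for $0<\eps<\eps_0$. There are a constant $M_0>0$ and a unique distribution $\cT(z,\xi)$ in $z\in\R$, supported in $\Sigma$ and smooth in $\xi\in\{|\xi|<1\}$, with the following property. Let $N\ge1$, let $\varphi\in C_c^\infty(\R)$ equal $1$ near $\Sigma\cap(z_{N+1},\infty)$, and set
\[
u_\varphi(t,x)=\lra{\cT(z,x/t),\varphi(z)t^z}.
\]
Then for every $I$ there are $C,M$ such that
\begin{equation}\label{main}
|Z^I(u-u_\varphi)|\le C\,\frac{(t-r)^{\la_+}}{t}\Big(\frac{t^{\la_+}}{t-r}\Big)^N(\ln t)^M
\end{equation}
in the region $\cD=\{t\ge3,\ t-r\ge t^{\la_+}(\ln t)^{M_0}\}$.
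\end{thm}

\begin{rmk}
Call $N$ \emph{separated} if $(N+1)\la_+-N\la_-<1$. This holds for all $N\le c/\eps$. The bands $\cI_1,\dots,\cI_N$ are then connected components of $\Sigma$. We write $u_k$ for the contribution of $\cI_k$, and we may take $u_\varphi=u_1+\dots+u_N$. (From now on $u_1$ has this meaning.) If $\Lambda\ne\{0\}$, the bands eventually overlap, which is the reason for the cutoff $\varphi$. If $G\equiv0$, the expansion consists of terms $t^{-k}(\ln t)^jf_{kj}(x/t)$.
\end{rmk}

\begin{rmk}
The rest of spacetime is covered by Proposition \ref{P:global}. After a change of the time variable that straightens the outgoing null cones, $u$ has a complete joint expansion at null and timelike infinity.
\end{rmk}

The next theorem computes the terms from the scattering data. For $x\ne0$, define
\begin{equation}\label{defW}
\cW(t,x)=\eps\wh A(q,\omega),\quad\text{where}\quad t-r=-R+\int_q^R\exp\big(\tfrac12G(\omega)\wh A(p,\omega)(\eps\ln r-\delta)\big)\,dp.
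\end{equation}

\begin{thm}\label{T2}
For $0<\eps<\eps_0$ we have $\wh A\in C^\infty$. Along each ray with $0<r/t<1$, the functions $\wh A(r-t,\omega)$ and $\cW$ have complete expansions with exponents in $\Sigma$. Let $k$ be separated, and let $\cW_k$ be the contribution of $\cI_k$ to $\cW$. Then, for $|x|<t$,
\begin{equation}\label{rec}
u_k(t,x)=\lim_{T\to\infty}\Big[\frac1{2\pi}\int_{\Sp}\cW_k(t+T,x+T\theta)\,dS_\theta-\frac1{4\pi}\int_{|x'|<T}F_k(t+|x'|,x+x')\frac{dx'}{|x'|}\Big],
\end{equation}
where $F_k$ depends only on $u_1,\dots,u_{k-1}$:
\[
F_k=-\sum_{m\ge1}\ \sum_{k_0+\dots+k_m=k,\ k_i\ge1}\frac1{m!}\frac{d^mg^{\alpha\beta}}{du^m}(0)\,u_{k_1}\cdots u_{k_m}\,\pa_\alpha\pa_\beta u_{k_0}.
\]
Moreover, for every $I$ there are $C,M$ such that, in $\cD$,
\begin{equation}\label{yuimp}
\Big|Z^I\Big(u-\frac{\eps}{2\pi}\int_{\Sp}\wh A(x\cdot\theta-t,\theta)\,dS_\theta\Big)\Big|\le C\big(t(t-r)\big)^{-1+\la_+}(\ln t)^M.
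\end{equation}
\end{thm}

\begin{rmk}
Formula \eqref{rec} is the higher order version of \eqref{yu}. The term $u_1$ has a second expression, \eqref{loy} below, which is the profile found in \cite{LOY}. In \cite{Y2,Y3}, $\wh A$ is only shown to be $C^N$ for $\eps$ small depending on $N$.
\end{rmk}

Finally, the exponents in Theorem \ref{T1} cannot be improved for any nonzero solution.

\begin{thm}\label{T3}
Suppose that $G\not\equiv0$ and that the data \eqref{init} are nonzero. If $\eps_0$ is small enough, then $\la_-<0<\la_+$, and the following statements hold.
\begin{enumerate}[\rm a)]
\item The support of $\cT$ contains $\cI_1$. For every $0<c<1$,
\[
\limsup_{t\to\infty}\frac{\ln\sup_{|x|\le ct}|u(t,x)|}{\ln t}=-1+\la_+.
\]
\item The support of $\cT$ contains $z_k$ for every $k\ge1$. In particular, if $N$ is separated and $\beta<z_{N+1}$, then $u-u_1-\dots-u_N$ fails to be $O(t^\beta)$ along some timelike ray.
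\item If $0<\la'<\la_+$, then \eqref{main} with $N=1$ and $u_\varphi=u_1$ fails in the region $t-r\ge t^{\la'}$ for some $|I|\le1$.
\end{enumerate}
\end{thm}

\begin{rmk}
We do not prove that the support of $\cT$ is all of $\Sigma$, and \eqref{rec} is proved only for separated $k$. The powers of $\ln t$ are not optimized. Unlike those in \cite{Y3,LOY}, the constants in our theorems may depend on $\eps$.
\end{rmk}

\subsection{Structure of this paper}
Section \ref{S2} introduces spaces of functions with continuous expansions. In Section \ref{S3} we straighten the null cones and prove decay at a rate that does not deteriorate under differentiation. This is what allows $\eps$ to be fixed. Section \ref{S4} shows that the forward solution operator of $\Box$ acts on our spaces. In Section \ref{S5} we prove Theorem \ref{T1}. The interval $\Lambda$ enters through a transport equation for the Jacobian of the straightening map. Once this equation is solved, every nonlinear term gains almost one power of $t-r$, and we can iterate. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{S6}.

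\section{Preliminaries}\label{S2}

\subsection{Notation}
We write $\Box=-\pa_t^2+\Delta$ and
\[
y=t-r,\qquad v=t+r,\qquad a=\ln(v/y),\qquad b=\ln y,\qquad \cC=\{y\ge1\}.
\]
Conditions such as $a\ge1$ always describe subsets of $\cC$. There $t\sim v=e^{a+b}$. Null infinity is $a=\infty$, and timelike infinity is $b=\infty$. The spatial derivatives at fixed $y$ are $\nabla_i=\pa_i+\omega_i\pa_t$, and $\nabla_r=\pa_t+\pa_r=2v^{-1}\pa_a$. We write $\Omega=(\Omega_{ij})$ and $D=(\pa_a,\Omega)$. For $a\ge1$, each $r\nabla_i$ is a combination of the fields $D$ with coefficients smooth in $(e^{-a},\omega)$. We fix a smooth function $\chi(a)$ that equals $0$ for $a\le2$ and $1$ for $a\ge3$.

\subsection{Dependence on $\eps$}
We fix
\[
\kappa=10^{-3},\qquad\gamma=10^{-1}.
\]
The threshold $\eps_0$ is decreased only finitely many times. In Sections \ref{S31} and \ref{S32} the constants do not depend on $\eps$, except through the constants in the hypothesis $(H_k)$ below. Afterwards they may depend on $\eps$. In an expression $C\eps$, the constant $C$ never depends on $\eps$ or on the number of derivatives.

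\subsection{Commuting vector fields}
We use the standard commutation relations, the Klainerman--Sobolev inequality, and the bound $y|\pa f|+t|\nabla f|\lesssim|Zf|$ in $\cC$.

We write $f=O_k(\varpi)$ if $|Z^If|\lesssim\varpi$ for $|I|\le k$, and $f=O_\infty(\varpi)$ if this holds for each $k$. We write $f=\wt O(\varpi)$ if for each $k$ there is $M$ with $f=O_k(\varpi\ln^M(2+t))$. In these definitions the fields $Z$ may be replaced by $\pa_a,\pa_b,\Omega$ where $a\ge1$, and by derivatives in $(\ln t,x/t)$ where $a$ is bounded.

A weight $t^\alpha y^\beta$ is comparable to a constant on each unit cube in these coordinates. So the usual interpolation and Moser inequalities apply. If $f_i=O_0(\varpi_i)$ and $f_i=O_k(\varpi_i')$ for such weights, with $\varpi_i\le\varpi_i'$, then
\begin{equation}\label{tame}
f_1=O_j\big(\varpi_1^{1-j/k}\varpi_1'^{\,j/k}\big),\qquad f_1f_2=O_k(\varpi_1\varpi_2'+\varpi_1'\varpi_2),\qquad F(f_1)=O_k(\varpi_1').
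\end{equation}
Here $j\le k$. In the last estimate $f_1$ is bounded, $F$ is smooth, and $F(0)=0$.

\subsection{Function spaces}
Consider smooth functions of variables $c_1,\dots,c_n$, each in a half-line $[c_j^0,\infty)$, and of a parameter $p$ in a compact manifold, possibly with corners.

\begin{defn}
An \emph{order} $K$ is a compact interval or a half-line $(-\infty,\beta]$. We set $H_K(c)=\max_{z\in K}z\,\mathrm{Re}\,c$ in the first case and $H_K(c)=\beta c$ in the second. We say that $f\in\cB(K_1,\dots,K_n)$ if $f$ extends to an entire function of those $c_j$ for which $K_j$ is compact, and each derivative of the extension in $(c,p)$ is bounded by $C\lra c^M\exp(\sum_jH_{K_j}(c_j))$ for some $C,M$.

An \emph{index set} $E$ is a locally finite union of compact intervals that is bounded above and satisfies $E-1\subset E$. A \emph{type} is a pair $E|\beta$ with $-\infty\le\beta<\infty$. Its \emph{top} is $\max(\sup E,\beta)$. We say that
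\[
f\in\cP(E_1|\beta_1,\dots,E_n|\beta_n)
\]
if, for all real $\beta_j'>\beta_j$, $f$ is a finite sum of elements of spaces $\cB(K_1,\dots,K_n)$ in which each $K_j$ is a compact interval contained in $E_j$ or equals $(-\infty,\beta_j']$. We omit $\beta_j$ when it is $-\infty$.
\end{defn}

A bounded range of a variable can be treated as a parameter. By the Paley--Wiener--Schwartz theorem \cite[Theorem 7.3.1]{Ho}, a function of compact order $K$ in $c$ has the form $\lra{\cT(z),e^{zc}}$ with $\supp\cT\subset K$, and conversely. The estimates in that theorem are uniform, so bounds and holomorphy in the other variables are retained. In particular, a partition of unity in $z$ splits such a function according to any cover of $K$ by overlapping intervals. A \emph{complete expansion with exponents in $E$} means membership in $\cP(E)$.

\begin{lem}\label{L:calc}
\begin{enumerate}[\rm(a)]
\item The spaces $\cP$ are preserved by differentiation, by continuous linear maps between spaces of smooth functions of the parameter, by translating $c_j$ by a smooth function of the parameter, and by substituting $e^{-c_j}$ for a parameter $\tau\in[0,\tau_0]$.
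\item If $f,f'$ have types $E|\beta$ and $E'|\beta'$ in a variable, with tops $m,m'$, then $ff'$ has type $(E+E')|\max(m+\beta',m'+\beta)$ in that variable.
\item Let $f$ have negative top in every variable, and let $F$ be smooth. Then $F(p,f)$ differs from its Taylor polynomial of degree $n$ in $f$ by a function whose tops tend to $-\infty$ as $n\to\infty$.
\item If $f$ has type $E|\beta$ in $c$, then $f(c'+c'')$ has this type in both $c'$ and $c''\ge0$.
\item If $f$ has types $E'|\beta'$ and $E''|\beta''$ in $c',c''\ge0$, then $\int_0^cf(c',c-c')\,dc'$ has type $(E'\cup E'')|\max(\beta',\beta'')$ in $c$. Moreover, $\int_{c^0}^c$ preserves types with $0\in E$, and $\int_c^\infty$ preserves types with negative top.
\end{enumerate}
In {\rm(d)} and {\rm(e)} the types in the other variables are unchanged.
\end{lem}

\begin{proof}
For the last claim of (a), expand each summand in $\tau$. The monomial $\tau^i$ shifts $K_j$ by $-i$, and the Taylor remainder has a half-line order as low as we wish. The other claims of (a) are immediate. Part (b) follows from $\cB(K)\cB(K')\subset\cB(K+K')$, part (c) from Taylor's formula, and part (d) from $H_K(c'+c'')\le H_K(c')+H_K(c'')$.

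For (e), let $f\in\cB(K',K'')$, and call the integral $g(c)$. If both orders are half-lines, then $g$ has the larger one as its order. If both are compact and they intersect, then $g(c)=c\int_0^1f(\theta c,(1-\theta)c)\,d\theta$ lies in $\cB(K'\cup K'')$. If $K''$ is compact and $\max K'<\min K''$, then
\[
g(c)=\int_0^\infty f(s,c-s)\,ds-\int_0^\infty f(c+s,-s)\,ds\in\cB(K'')+\cB(K').
\]
Up to symmetry, the remaining case is that a compact $K''$ meets $K'=(-\infty,\beta]$. We then split $K''$ into its parts in $(-\infty,\beta+2\eta]$ and $[\beta+\eta,\infty)$, with $\eta>0$ arbitrarily small, and use the previous cases. The claim about $\int_{c^0}^c$ is the case where $f$ is independent of $c''$. The last claim follows by writing the integral as $\int_0^\infty f(c+s)\,ds$.
\end{proof}

\begin{lem}\label{L:spec}
Let $f\in\cP(E)$. In a decomposition of $f$ with half-line order $(-\infty,\beta]$, add the distributions of the summands of compact order. On $(\beta,\infty)$ the result does not depend on the decomposition. This defines a distribution $\cT_f$, whose support we call the \emph{spectrum} of $f$. If $f=O(e^{\alpha c})$, the spectrum lies in $(-\infty,\alpha]$. For $\varphi\in C_c^\infty(\R)$ we set
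\[
\varphi(\pa_c)f=\lra{\cT_f,\varphi(z)e^{zc}}.
\]
Likewise, a function $f(a,b)\in\cP(E_1,E_2)$ has a joint distribution on $\R^2$, defined by the summands with two compact orders. Its support, the \emph{joint spectrum}, has the following properties.
\begin{enumerate}[\rm(i)]
\item Suppose that $f=O(e^{\alpha a})$ for each large fixed $b$. Then the joint spectrum lies in $(-\infty,\alpha]\times\R$, and $\varphi(\pa_b)f=O(e^{\alpha'a})$ for each $\alpha'>\alpha$, locally uniformly in $b$.
\item If the spectrum in $b$ lies in a closed set $E'$ for every $a$, then the joint spectrum lies in $\R\times E'$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\cT$ has compact support and that $g(c)=\lra{\cT,e^{zc}}$ is $O(e^{\alpha c})$ as $c\to+\infty$. Then
\[
\lra{\cT,(\zeta-z)^{-1}}=\int_0^\infty e^{-\zeta c}g(c)\,dc
\]
extends holomorphically to $\mathrm{Re}\,\zeta>\alpha$. The jump of the left side across the real axis is a multiple of $\cT$, so $\cT=0$ on $(\alpha,\infty)$. This proves the one variable statements.

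In two variables, form the distribution in one variable and pair it with a test function. We get a function of the other variable with a complete expansion. Its distribution is the joint distribution paired with the same test function. This shows that the joint distribution is well defined, and proves (ii) and the first part of (i). For the second part, use a decomposition whose half-line orders lie below $\alpha$ and below $\supp\varphi$.
\end{proof}

\begin{defn}
A smooth function on $\cC$ belongs to $\cA(E_1,E_2|\beta)$ if it satisfies two conditions. For $a\ge1$, it lies in $\cP(E_1,E_2|\beta)$ as a function of $(a,b)$ with parameter $\omega$. On each set $\{a\le a_1\}$, it lies in $\cP(E_2|\beta)$ as a function of $\ln t$ with parameter $x/t$.
\end{defn}

By Lemma \ref{L:calc}(a) the two conditions agree on overlaps, and they may be checked separately on $\{a\le4\}$ and $\{a\ge3\}$. Also $\varphi(\pa_b)=\varphi(\pa_{\ln t})$, and we denote this operator by $\varphi(S)$.

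We record one consequence of Lemma \ref{L:calc}. On a set $\{a\ge a_1\}$ with $a_1>0$, integration at fixed $x$ satisfies
\begin{equation}\label{inty}
f\in\cP(E|\alpha,(E-1)|\beta)\quad\Longrightarrow\quad\int_1^yf\,dy'\in\cP\big(E|\alpha,\ E|\max(\alpha,\beta+1)\big).
\end{equation}
Indeed, by (a) we may replace $a$ with $a'=\ln(r/y)=a+\ln((1-e^{-a})/2)$. The integral becomes $\int_0^be^{b'}f(a'+b-b',b')\,db'$, and we apply (d) and (e).

\section{Estimates of all orders for a fixed $\eps$}\label{S3}

We first straighten the outgoing null cones. A weighted energy estimate then shows that each vector field costs at most a factor $t^\kappa$. In the last subsection we remove this loss by trading four derivatives for half a power of $t$.

Let $T_0=2R+4$. In this section $u$ stands for $\chi(t-T_0+2)u(t-T_0,x)$. This function is smooth on $\R^{1+3}$ and is supported in $\{y\ge4\}$. It solves $g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=f_0$, where $f_0\in C_c^\infty(\{a<2\})$. By \eqref{lind} we may assume that
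\begin{equation}\label{low}
|\pa u|\le C\eps t^{-1},\qquad |Z^Iu|\lesssim\eps t^{-1+\kappa/4}\quad\text{for }|I|\le2002.
\end{equation}
We say that $(H_k)$ holds if $|Z^Iu|\lesssim\eps t^{-1+\kappa(1+|I|)}$ for all $|I|\le k$.

\subsection{Straightening the null cones}\label{S31}
Given a function $h(t,x)$, set
\[
\Psi(t,x)=(t+h,x),\quad \phi=u\circ\Psi,\quad w=u_t\circ\Psi,\quad W=rw,\quad J=1+h_t,\quad n_i=\omega_i+\nabla_ih.
\]
Thus $\phi_t=Jw$. The image under $\Psi$ of a cone $\{y=\mathrm{const}\}$ is null exactly when
\begin{equation}\label{eik}
-1-2g^{0i}(\phi)n_i+g^{ij}(\phi)n_in_j=0.
\end{equation}
For small $\phi$ and $\nabla h$, the implicit function theorem turns \eqref{eik} into $\nabla_rh=\cH(\phi,\Omega h/r,\omega)$. Here $\cH$ is smooth, and
\[
\cH(\phi,p,\omega)=-\tfrac12G(\omega)\phi+\cH_2(\phi,p,\omega),\qquad \cH_2=O(\phi^2+|p|^2).
\]
We define $h$ by
\begin{equation}\label{HJ}
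\pa_ah=\tfrac v2\chi(a)\cH(\phi,\Omega h/r,\omega),\qquad h=0\quad\text{for }a\le2.
\end{equation}
For each $b$ this is a Hamilton--Jacobi equation on $\Sp$. Estimates for $W$ always refer to the region $a\ge1$.

\begin{lem}\label{L:HJ}
The problem \eqref{HJ} has a smooth solution in $\cC$, which vanishes for $y\le4$. We have $|h|\le C\eps t^\kappa$ and $\frac12t^{-\kappa}\le J\le2t^\kappa$. Thus, with $h$ extended by zero, $\Psi$ is a diffeomorphism of $\R^{1+3}$. If $(H_{k+1})$ holds, then
\begin{equation}\label{linloss}
h,\ t\phi,\ y(J-1),\ yW,\ \ln J=O_k(\eps t^{(13k+7)\kappa}).
\end{equation}
\end{lem}

\begin{proof}
In this proof $\pa$ denotes any of $\pa_a,\pa_b,\Omega$, and $e_k=(6k-3)\kappa$. We show that $(H_k)$ implies $|\pa^kh|+t|\pa^k\phi|\lesssim\eps t^{e_k}$ for $k\ge1$. We make the bootstrap assumptions $|h|\le\sqrt\eps\,t^\kappa$ and $|\pa^jh|\le\sqrt\eps\,t^{e_j}$ for $j=1,2$. Then \eqref{HJ} gives $|h|\le C\eps t^\kappa$.

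Conjugating a field $Z$ by the time translation through $s$ changes it by $s$ times a constant vector field. Hence, for $|s|\le t^\kappa$ and $j+m\le k$,
\[
|\pa^j\pa_s^m[u(t+s,x)]|\lesssim\eps t^{-1+\kappa(1+2j+m)}.
\]
Assume the bounds of order less than $k$. In the chain rule for $\pa^k\phi$, each term other than $w\pa^kh$ is such a derivative times $\pa^{k_1}h\cdots\pa^{k_m}h$. Here $j+\sum k_i=k$, and either $j\ge1$ or $m\ge2$. Since $1+2j+m+6(k-j)-3m\le6k-3$, we get
\[
\pa^k\phi=w\pa^kh+O(\eps t^{-1+e_k}).
\]
Next consider $\pa^k(\frac v2\chi\cH_2)$. The term with $k+1$ derivatives of $h$ is $\frac v{2r}\chi\cH_p\cdot\Omega\pa^kh$. The terms containing a $k$-th derivative of $h$ are $O(t^{-1/2}m_k)$, where $m_k(a,b)$ is the maximum of all $|\pa^kh|$ on the sphere. Every other term is bounded by $t$ times a product of at least two factors $\sqrt\eps\,t^{-1+3\kappa+6\kappa j_i}$ with $\sum j_i\le k$, so it is $O(\eps t^{e_k})$. Therefore
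\[
\big|(\pa_a-\tfrac v{2r}\chi\cH_p\cdot\Omega)\pa^kh\big|\le(C\eps+C_kt^{-1/2})m_k+C_k\eps t^{e_k}.
\]
The coefficient $C\eps$ comes from $v|Gw|$ alone, so it is at most $\kappa<e_k$ for every $k$. Integration along characteristics and Gronwall's inequality give $m_k\lesssim\eps t^{e_k}$. For $k\le2$ this closes the bootstrap. The solution is then global, because a smooth solution of \eqref{HJ} continues as long as these $C^2$ bounds hold.

For $a\le4$ we have $|J-1|\le C\eps$. For $a\ge3$, differentiating $\nabla_rh=\cH$ in $t$ gives
\begin{equation}\label{Jlin}
\pa_aJ=\tfrac v{2r}(\cH_\phi WJ+\cH_p\cdot\Omega J).
\end{equation}
Since $|W|\le C\eps$, it follows that $J>0$ and $|\ln J|\le C\eps a$. The remaining bounds in \eqref{linloss} follow from $J=1+h_t$, $W=r\phi_t/J$ and the chain rule.
\end{proof}

In particular, by \eqref{low},
\begin{equation}\label{low2}
h,\ t\phi,\ y(J-1),\ yW,\ \ln J=O_3(\eps t^{\gamma/2}).
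\end{equation}

We now write down the equations for the new unknowns. Let $X=(\phi,h/t)$. We denote by $\cN$ any finite sum of terms
\[
F(e^{-a},\omega,D^{\le2}X)\,Y,\qquad F\text{ smooth},\quad F(\cdot,\cdot,0)=0,\quad Y\in\{D^{\le1}W,\ D^{\le2}\phi\}.
\]
The chain rule gives $u_{ti}=\nabla_iw-n_iu_{tt}$ and
\[
u_{ij}=\nabla_i\nabla_j\phi-n_i\nabla_jw-n_j\nabla_iw-(\nabla_in_j)w+n_in_ju_{tt},
\]
with the derivatives of $u$ evaluated at $\Psi(t,x)$. For $a\ge3$, the coefficient of $u_{tt}$ in \eqref{qwe} vanishes by \eqref{eik}. What remains is
\[
2(g^{0i}-g^{ij}n_j)\nabla_iw-g^{ij}(\nabla_in_j)w+g^{ij}\nabla_i\nabla_j\phi=0,
\]
that is, $2r\nabla_rW=r^2\nabla_i\nabla_i\phi+\cN$. We also have $\Box\phi=\nabla_i\nabla_i\phi-2r^{-1}\nabla_r(r\phi_t)$ and $r\phi_t=JW$. Thus, for $a\ge3$,
\begin{align}
\pa_aW&=\mathcal L\phi+\cN,\label{eW}\\
\pa_aJ&=\wt\la J+Q,\qquad \wt\la=-\tfrac v{4r}GW,\quad Q=\tfrac v2\pa_t[\cH_2(\phi,\Omega h/r,\omega)],\label{eJ}\\
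r^2\Box\phi&=-2r\nabla_r\big((J-1)W\big)+\cN.\label{ephi}
\end{align}
Here $\mathcal L$ is a second order operator in $D$ with coefficients smooth in $(e^{-a},\omega)$. For $a\le4$ we simply use that $\Psi$ pulls $\pa_\alpha$ back to $\pa_\alpha-J^{-1}h_\alpha\pa_t$. This gives
\begin{equation}\label{eint}
t^2(\Box\phi-f_0)=F\big(x/t,(t\pa)^{\le2}X\big),
\end{equation}
where $F$ is smooth and vanishes to second order at $X=0$.

\subsection{A weighted energy estimate}\label{S32}
The weight and the Hardy inequality in this subsection are variants of those of Alinhac \cite{Al} and Lindblad \cite{L08}. We work in the original coordinates. Set
\[
\rho=y\circ\Psi^{-1},\qquad \Xi=\exp(\kappa\rho^{-1/2}\ln t),\qquad P=g^{\alpha\beta}(u)\pa_\alpha\pa_\beta,\qquad V=\frac{dg^{\alpha\beta}}{du}(u)\,u_{\alpha\beta}.
\]
Then $1\le\Xi\le t^{\kappa/2}$ in $\{y\ge4\}$.

\begin{lem}\label{L:en}
For smooth $f$ supported in $\{y\ge4\}$, let $\cE[f]^2=\int(f_t^2+g^{ij}f_if_j)\,\Xi\,dx$. Then
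\[
\frac d{dt}\cE[f]\le\Big(\frac\kappa{2t}+Ct^{-5/4}\Big)\cE[f]+\|\Xi^{1/2}(P+V)f\|_{L^2}.
\]
\end{lem}

\begin{proof}
By \eqref{low2} and \eqref{eW},
\begin{equation}\label{Wunif}
\pa_aW=O_1(\eps t^{-1/2})\qquad\text{for }a\ge3.
\end{equation}
We integrate from $a=3$, where $y\sim t$, and get $W=O_1(\eps y^{-1/2})$. Then \eqref{Jlin} gives $\pa_a\ln J=O_1(\eps y^{-1/2})$, and hence $\ln J=O_1(\eps y^{-1/2}\ln t)$. Together with \eqref{low2}, this shows that for $a\ge1$
\begin{equation}\label{Jder}
|\pa_tW|\le C\eps y^{-3/2},\qquad|\pa_t\ln J|\le C\eps y^{-3/2}\ln t,\qquad|\nabla_r\ln J|\le C\eps/t.
\end{equation}
In the rest of the proof, these functions, $J$, $a$ and $n_i$ are composed with $\Psi^{-1}$. We have $\pa\rho=J^{-1}(1,-n)$ and $n_r:=n\cdot\omega\sim1$.

For $a\ge1$ we have $u_{tt}=\pa_tW/(rJ)$ and $|\pa^2u|\lesssim|u_{tt}|+t^{-1}|Z\pa u|$. Also $\rho\lesssim t^\kappa(t-r)$. For $a\le1$ we have $|\pa^2u|\lesssim\eps t^{-3+\kappa}$. So \eqref{low} and \eqref{Jder} give $|V|\le C\eps/(t\rho J)$. By \eqref{Jder} again,
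\[
\pa_r\ln\frac{r^2\Xi}{J}=\frac2r-\nabla_r\ln J+\frac{n_r}{J}\Big(\frac\kappa2\rho^{-3/2}\ln t+\pa_t\ln J\Big)\ge0.
\]
An integration by parts on each ray now yields
\[
\int\frac{f^2}{\rho^2J^2}\,\Xi r^2dr\lesssim\int f^2\pa_r(\rho^{-1})\frac{r^2\Xi}{J}\,dr\le2\int\frac{|f||f_r|}{\rho J}\,\Xi r^2dr.
\]
By the Cauchy--Schwarz inequality, $\|\Xi^{1/2}Vf\|_{L^2}\le C\eps t^{-1}\cE[f]$.

Next, multiply the identity
\[
\pa_t(f_t^2+g^{ij}f_if_j)-2\pa_i(g^{ij}f_tf_j+g^{0i}f_t^2)=-2f_tPf+O(\eps t^{-1}|\pa f|^2)
\]
by $\Xi$ and integrate. The derivative of $\ln t$ in $\Xi$ contributes at most $\frac\kappa{2t}\cE^2$ to $\frac d{dt}\cE^2$. The derivatives of $\rho$ contribute the integral of $-\frac\kappa2J^{-1}\rho^{-3/2}\Xi\ln t$ times
\[
g^{ij}(f_i+n_if_t)(f_j+n_jf_t)+(1+2g^{0i}n_i-g^{ij}n_in_j)f_t^2.
\]
For $a\ge3$ this contribution is nonpositive by \eqref{eik}. For $a\le3$ we have $\rho\sim t$, and it is $O(t^{-5/4}\cE^2)$. The lemma follows for small $\eps$.
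\end{proof}

\subsection{Estimates with a linear loss}

\begin{prop}\label{P:loss}
There is $\eps_0>0$ such that, for $\eps<\eps_0$, $(H_k)$ holds for every $k$.
\end{prop}

\begin{proof}
As in \cite{L08}, translations are treated before the other fields. Let $\|I\|$ count each translation in $Z^I$ once and each other field twice. Set $n_0=2000$ and $\vartheta(n)=\frac\kappa4+\frac\kappa2(n-n_0)_+$. We claim that
\begin{equation}\label{enind}
\|\pa Z^Iu\|_{L^2}\lesssim t^{\vartheta(\|I\|)}.
\end{equation}
For $\|I\|\le n_0$ this follows from $|\pa Z^Iu|\lesssim t^{-1+\kappa/4}y^{-1}$. If $\|I\|>n_0$ and \eqref{enind} is known up to weight $\|I\|+4$, then the Klainerman--Sobolev inequality and an integration in $r$ give
\begin{equation}\label{KS}
|Z^Iu|\lesssim t^{-1/2+\vartheta(\|I\|+4)}=t^{-1+\frac\kappa4+\frac\kappa2(\|I\|-996)}.
\end{equation}
So the claim implies the proposition.

Let $n=\|I\|>n_0$, and assume \eqref{enind} for smaller weights. Commute $Z^I$ with the equation, for $t\ge T_0+1$. A nonzero commutator of a field $Z$ with $\pa$ or $\Box$ lowers the weight by two. Hence $(P+V)Z^Iu$ consists of two kinds of terms.

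First, there are at most $n$ terms in which one translation falls on $g^{\alpha\beta}(u)$ and all other fields fall on $u$. Their sum is bounded by $C\eps nt^{-1}$ times an average of quantities $|\pa Z^{I'}u|$ with $\|I'\|=n$.

All other terms have the form
\[
F(u)\,Z^{I_1}u\cdots Z^{I_m}u\ \pa Z^{I_0}u,\qquad m\ge1,\quad n_j:=\|I_j\|\le n-1,\quad\sum_{j=0}^mn_j\le n+1.
\]
We put a factor with the largest $n_j$ in $L^2$. If $j\ne0$, we use Hardy's inequality $\|f/y\|_{L^2}\lesssim\|\pa f\|_{L^2}$ and $y|\pa Z^{I_0}u|\lesssim|ZZ^{I_0}u|$. The remaining factors have weight at most $n_j+2\le(n+5)/2$, so \eqref{KS} is available for them. Such a factor is $O(t^{-1+\kappa/4})$ if $n_j\le n_0$, by \eqref{low}. If $n_j>n_0$, it is $O(t^{-1+\kappa/4+\kappa(n_j-2)/2})$, and then the largest weight exceeds $n_0$ as well. In both cases the $L^2$ norm of the term is $O(t^{-1+\kappa/4+\vartheta(n-1)})$. After multiplication by $\Xi^{1/2}\le t^{\kappa/4}$, it is $O(t^{-1+\vartheta(n)})$.

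By Lemma \ref{L:en}, the function $\cE_n=\max_{\|I\|=n}\cE[Z^Iu]$ satisfies
\[
\cE_n'\le\Big(\frac{\kappa/2+C\eps n}{t}+Ct^{-5/4}\Big)\cE_n+C_nt^{-1+\vartheta(n)}.
\]
If $C\eps(n_0+1)<\kappa/4$, then $\kappa/2+C\eps n<\vartheta(n)$ for all $n>n_0$ simultaneously. Gronwall's inequality gives \eqref{enind}.
\end{proof}

\subsection{Removing the loss}

\begin{prop}\label{P:con}
We have $h,\ t\phi,\ yW=O_\infty(t^\gamma)$.
\end{prop}

\begin{proof}
Let $\alpha_k$ be the infimum of all $\alpha\ge0$ such that $h,t\phi=O_k(t^\alpha)$ in $\cC$ and $yW=O_k(t^\alpha)$ for $a\ge3$. By Lemma \ref{L:HJ} and Proposition \ref{P:loss}, $\alpha_k\le(13k+7)\kappa$. We claim that
\begin{equation}\label{gain}
\alpha_k\le\max(\tfrac12,\ \alpha_{k+4}-\tfrac12).
\end{equation}
Iteration gives $\alpha_k\le\max(\frac12,\alpha_{k+4j}-\frac j2)$ for every $j$. Since $52\kappa<\frac12$, we get $\alpha_k\le\frac12$ for all $k$. By interpolation, $\alpha_k\le\alpha_0<\gamma$, and the proposition follows.

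To prove \eqref{gain}, take $\beta>\max(0,\alpha_{k+4}-1)$. Then $X=O_{k+4}(t^\beta)$ and $W=O_{k+4}(t^{\beta+1}/y)$. We estimate products by \eqref{tame}, with \eqref{low2} as the low order bound. This gives, for $a\ge3$,
\[
\cN,\ Q=O_{k+2}(t^{\beta+\gamma}/y),\qquad Q=O_0(t^{-1+\gamma}).
\]
Integrating \eqref{eW} from $a=3$, where $y\sim t$, we obtain $W=O_{k+2}(t^{\beta+\gamma})$.

Let $\Theta_0=\int_3^a\wt\la\,da'$. Then $|\Theta_0|\le\kappa a$ and $\Theta_0=O_{k+2}(t^{\beta+\gamma})$. By the chain rule and interpolation, $e^{\pm\Theta_0}$ is $O_0(t^\kappa)$ and $O_{k+2}(t^{\beta+\gamma+2\kappa})$. We integrate $\pa_a(e^{-\Theta_0}J)=e^{-\Theta_0}Q$ and find that $e^{-\Theta_0}J$ is $O_0(1)$ and $O_{k+2}(t^{\beta+\gamma+2\kappa})$. Hence $J=O_{k+2}(t^{\beta+2\gamma})$.

Both $J-1$ and $W$ are $O_0(t^\gamma/y)$, so $(J-1)W=O_{k+2}(t^{\beta+3\gamma}/y)$. By \eqref{ephi} and \eqref{eint},
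\[
\Box\phi=O_{k+1}(t^{\beta+3\gamma-2}/y)\qquad\text{in }\cC.
\]
We commute with $Z^I$ and apply the elementary estimate \eqref{maj} below. This gives $t\phi=O_{k+1}(t^{\beta+4\gamma})$. The same bound for $h$ follows by integrating \eqref{HJ}. Finally, $yW=yr\phi_t-y(J-1)W=O_k(t^{\beta+4\gamma})$. Since $4\gamma<\frac12$, we have proved \eqref{gain}.
\end{proof}

\section{A general result for inhomogeneous wave equations}\label{S4}

For $F$ supported in $\cC$, the forward solution of $\Box f=F$ is
\[
\cR F(t,x)=-\frac1{4\pi}\int_{\R^3}F(t-|x-x'|,x')\frac{dx'}{|x-x'|}.
\]
The following proposition is in the spirit of Melrose's push-forward theorem \cite{Me} and of \cite{BVW,HV}. We prove it by writing $\cR$ as a double convolution.

\begin{prop}\label{P:lin}
Let $E$ be an index set containing $0$. Let $f\in C^\infty(\R^{1+3})$ be supported in $\cC$. If $t^2\Box f\in\cA(E,(E-1)|\beta)$, then $f\in\cA(E-1,(E-1)|\beta)$.
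\end{prop}

\subsection{A representation formula}
For a function $\psi$ on $\Sp$, let $\mathcal M\psi(\mu,\omega)$ be its mean over the circle $\{\theta\cdot\omega=\mu\}$. On spherical harmonics of degree $\ell$, $\mathcal M$ is multiplication by the Legendre polynomial $P_\ell(\mu)$, and each derivative of $P_\ell$ grows at most polynomially in $\ell$. So $\mathcal M$ is continuous from $C^\infty(\Sp)$ to $C^\infty([-1,1]\times\Sp)$.

Write $x'=r'\theta$ in the formula for $\cR F$. Replace $\mu=\theta\cdot\omega$ by the variable $t'=t-|x-x'|$, and set $y'=t'-r'$, $v'=t'+r'$. We obtain the classical formula
\begin{equation}\label{riem}
r\cR F=-\frac14\int_1^y\int_y^v\mathcal M[r'F(y',v',\cdot)](\mu,\omega)\,dv'dy',\qquad\mu=1-\frac{2(y-y')(v-v')}{(v-y)(v'-y')}.
\end{equation}
In particular, for $s>0$,
\begin{equation}\label{maj}
|F|\le t^{s-2}\psi(y)\quad\Longrightarrow\quad|\cR F|\lesssim t^{s-1}\int_1^y\psi(y')\,dy'.
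\end{equation}

\subsection{Proof of Proposition \ref{P:lin}}
Let $F$ be smooth and supported in $\cC$, with $t^2F\in\cA(E,(E-1)|\beta)$. We first treat two special cases.

(a) \emph{If $a$ is bounded on $\supp F$, then $\cR F$ has the required expansion on each set $\{a\le a_1\}$.} Write $t^2F=\psi(\ln t,x/t)$. Then
\[
\cR F(t,t\xi)=-\frac1{4\pi}\int_{|\zeta|<1}\psi\Big(\ln t+\ln(1-|\zeta|),\frac{\xi-\zeta}{1-|\zeta|}\Big)\frac{d\zeta}{|\zeta|(1-|\zeta|)^2}.
\]
We may assume that each summand of $\psi$ has compact support in $\{|x|/t<1\}$. On the support of the integrand, $|\xi-\zeta|\le1-|\zeta|$, so $1-|\zeta|\ge(1-|\xi|)/2$. Only bounded translations of $\ln t$ occur, and each summand keeps its order.

(b) \emph{If $a\ge2$ on $\supp F$, then $\cR F$ has the required expansion for $a\ge1$.} The function $\psi=-\frac14yvrF$ lies in $\cP(E,E|\beta+1)$ for $a,b\ge0$. In \eqref{riem} we substitute
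\[
y'=e^{c_1},\quad y=e^{c_1+c_2},\quad v'=e^{c_1+c_2+c_3},\quad v=e^{c_1+c_2+c_3+c_4},\qquad c_j\ge0.
\]
With $\tau_j=e^{-c_j}$, this gives
\begin{gather*}
r\cR F=\int_{c_1+c_2=b}\ \int_{c_3+c_4=a}\mathcal M[\psi(c_2+c_3,c_1,\cdot)](\mu,\omega)\,dc_3\,dc_1,\\
\mu=1-\frac{2\tau_3(1-\tau_2)(1-\tau_4)}{(1-\tau_2\tau_3)(1-\tau_3\tau_4)}.
\end{gather*}
Only points with $\tau_2\tau_3\le e^{-2}$ and $\tau_3\tau_4\le e^{-1}$ matter. After multiplication by a cutoff, we may therefore regard $\mu$ as a smooth map from $[0,1]^3$ to $[-1,1]$. By parts (a) and (d) of Lemma \ref{L:calc}, the integrand has type $E|\beta+1$ in $c_1$ and type $E$ in $c_2,c_3,c_4$. Two applications of part (e) give $r\cR F\in\cP(E,E|\beta+1)$, as required.

Now let $F=\Box f$, $f_1=\cR(\chi F)$ and $f_2=\cR((1-\chi)F)$. By (b) and (a), $\chi f_1$ and $(1-\chi)f_2$ lie in the required space. Moreover, both $f_i$ have the required expansion for $1\le a\le4$. Since
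\[
(1-\chi)f_1=\cR\big(\chi(1-\chi)F-[\Box,\chi]f_1\big),\qquad\chi f_2=\cR\big(\chi(1-\chi)F+[\Box,\chi]f_2\big),
\]
and both sources are supported in $\{2\le a\le3\}$, we can apply (a) and (b) once more. This finishes the proof.\qed

\section{Proof of Theorem \ref{T1}}\label{S5}

We first expand the straightened solution at null infinity, and then at timelike infinity. After relating the exponents to $\wh A$, we undo the change of variables. From now on $u$ is again the solution of \eqref{qwe}--\eqref{init}. With $\bar h=h-T_0$, we have $\phi(t,x)=u(t+\bar h,x)$ for large $t$.

Set $\beta_0=-1+\gamma$. By \eqref{eW} and Proposition \ref{P:con}, the limit $W_\infty(y,\omega)=\lim_{a\to\infty}W$ exists, is smooth, and is $O_\infty(y^{\beta_0})$. Define
\[
\la(y,\omega)=-\tfrac12G(\omega)W_\infty(y,\omega).
\]
The range of $\la$ is a compact interval that contains $0$ and lies in $[-\kappa,\kappa]$. For now we take this range as the definition of $\Lambda=[\la_-,\la_+]$. Lemma \ref{L:id} shows that it is the interval of the introduction. Set
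\[
\Sigma_k=\bigcup_{j\ge k}j(\Lambda-1)\quad(k\ge0),\qquad E=1+\Sigma_1=\Lambda+\Sigma_0.
\]
These are index sets, with $\Sigma_1=\Sigma$, $\Sigma_j+\Sigma_k=\Sigma_{j+k}$ and $\Sigma_0\subset E$.

\begin{prop}\label{P:global}
We have $\phi,\ h/t\in\cA(\Sigma_1,\Sigma_1)$ and $tw\in\cA(\Sigma_0,\Sigma_1)$.
\end{prop}

The proof occupies the next two subsections. We use Lemma \ref{L:calc} throughout.

\subsection{The expansion at null infinity}\label{S51}
We work in $\{a\ge3\}$, and abbreviate $\cP(E'|\alpha,\Sigma_1|\beta_0)$ as $[E'|\alpha]$. Since $\beta_0>\max\Sigma_1$, the type in $b$ is only an upper bound here. We claim that, for all $\alpha\le\beta_0$,
\begin{equation}\label{inda}
X\in[\Sigma_1|\alpha],\qquad W\in[\Sigma_0|\alpha+1].
\end{equation}
For $\alpha=\beta_0$ this is Proposition \ref{P:con}. Assume \eqref{inda} for some $\alpha\le\beta_0$. The tops of $X$ and $W$ in $a$ are at most $\beta_0$ and $\gamma$. Hence
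\[
\mathcal L\phi+\cN\in[\Sigma_1|\alpha+\gamma],\qquad Q\in[(1+\Sigma_2)|\alpha+\gamma].
\]
For $Q$ we used $v\pa_t=e^a(\pa_b-\pa_a)+\pa_a$. Integrating \eqref{eW} from $a=\infty$, we get $W-W_\infty\in[\Sigma_1|\alpha+\gamma]$. As $v/(2r)=1/(1-e^{-a})$, the same space contains $\wt\la-\la$, the function
\[
\Theta=-\int_a^\infty(\wt\la-\la)\,da',
\]
and $e^{\pm\Theta}-1$.

By \eqref{eJ}, $J'=e^{-\Theta}J-1$ solves $\pa_aJ'=\la J'+\la+e^{-\Theta}Q$. Therefore
\[
J'(a)=e^{\la(a-3)}J'(3)+\int_3^ae^{\la(a-a')}(\la+e^{-\Theta}Q)(a')\,da'.
\]
As a function of $(c,b)$, $e^{\la c}$ lies in $\cB(\Lambda,(-\infty,0])$. So Lemma \ref{L:calc}(e) gives $J'\in[E|\alpha+\gamma]$. It follows that
\[
h_t=J-1\in[E|\alpha+2\gamma],\qquad(r\phi)_t=JW\in[E|\alpha+2\gamma].
\]
By \eqref{inty}, $h$ and $r\phi$ lie in $\cP(E|\alpha+2\gamma,E|\gamma)$. That is, $X\in[\Sigma_1|\alpha+2\gamma-1]$. We have proved \eqref{inda} with $\alpha-\frac12$ in place of $\alpha$, and the claim follows.

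\subsection{The expansion at timelike infinity}
We claim that, for all $\beta\le\beta_0$,
\begin{equation}\label{indb}
X\in\cA(\Sigma_1,\Sigma_1|\beta),\qquad W\in\cP(\Sigma_0,\Sigma_1|\beta)\quad\text{for }a\ge3.
\end{equation}
For $\beta=\beta_0$ this follows from \eqref{inda} and Proposition \ref{P:con}. Assume \eqref{indb} for some $\beta\le\beta_0$, and set $\beta'=\beta+\beta_0$.

We have $J-1\in\cA(E,\Sigma_1|\beta)$. The right sides of \eqref{ephi} and \eqref{eint} are at least quadratic, and each factor has top at most $\beta_0$ in $b$. Thus
\begin{equation}\label{src}
t^2\Box\phi\in\cA(E,\Sigma_2|\beta').
\end{equation}
Proposition \ref{P:lin} gives $\phi\in\cA(\Sigma_1,\Sigma_1|\beta')$. The right side of \eqref{HJ} then lies in $\cA(E,E|\beta'+1)$, and so does its integral $h$. On $\{a=3\}$, the function $W=r\phi_t-(J-1)W$ has type $\Sigma_1|\beta'$ in $b$. The right side of \eqref{eW} lies in $\cP(\Sigma_1,\Sigma_1|\beta')$, so $W\in\cP(\Sigma_0,\Sigma_1|\beta')$.

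This is \eqref{indb} for $\beta'$, and the claim follows. For $a\le4$, the expansion of $tw$ follows from $w=\phi_t/J$. Proposition \ref{P:global} is proved.\qed

\subsection{The relation with the scattering data}

\begin{lem}\label{L:id}
There is a smooth function $B(y,\omega)>0$, equal to $1$ for $y\le4$, such that for $a\ge3$
\begin{equation}\label{JW}
J=Br^\la+\wt O(t^{-1+2\la_+}),\qquad W=W_\infty+\wt O(t^{-1+\la_+}).
\end{equation}
The functions $B-1$ and $W_\infty$ lie in $\cP(\Sigma_1)$ in the variable $b$. Moreover,
\begin{equation}\label{idA}
W_\infty(y,\omega)=-\eps\wh A(\wh q(y,\omega),\omega),\qquad\wh q=T_0-1-\int_1^yBe^{\la\delta/\eps}\,dy'.
\end{equation}
In particular, $\la$ and $\frac\eps2G\wh A$ have the same range.
\end{lem}

\begin{proof}
By Proposition \ref{P:global} and \eqref{eW}, we have $W-W_\infty,\ \Theta\in\cP(\Sigma_1,\Sigma_1)$, $W_\infty\in\cP(\Sigma_1)$, and $Q\in\cP(1+\Sigma_2,\Sigma_2)$. By \eqref{eJ}, $e^{-\la a-\Theta}J$ converges as $a\to\infty$ to
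\[
B_0=e^{-3\la-\Theta(3)}J(3)+\int_3^\infty e^{-\la a-\Theta}Q\,da,
\]
and $J=B_0e^{\la a}+\wt O(t^{-1+2\la_+})$. Since $J\gtrsim t^{-\kappa}$, we have $B_0>0$. Set $B=(2/y)^\la B_0$. Then \eqref{JW} follows from $Br^\la=B_0e^{\la a}(1-e^{-a})^\la$. Taylor's formula reads
\begin{equation}\label{tay}
e^{\pm\la a}=\sum_{j<n}\frac{(\pm\la a)^j}{j!}+\frac{(\pm\la a)^n}{(n-1)!}\int_0^1(1-\theta)^{n-1}e^{\pm\theta\la a}\,d\theta,
\end{equation}
and the last term lies in $\cB(\pm\Lambda,(-\infty,n\beta_0])$. Hence $B_0-1$ and $B-1$ lie in $\cP(\Sigma_1)$.

Let $q$ be the optical function of Section \ref{sec:scat}, and set $\wt q(t,x)=q(t+\bar h,x)$. Keep $y$ bounded and let $r\to\infty$. At $(t+\bar h,x)$ we have $t^{-\kappa}\lesssim|q_t|\lesssim t^\kappa$ and $q_i+\omega_iq_t=O(t^{-1+2\kappa})$. The vectors $-(q_i/q_t)_i$ and $(n_i)_i$ both solve \eqref{eik}, and both equal $\omega+O(t^{-1+\gamma/2})$. So both have radial component $1-\frac12G\phi+O(t^{-2+\gamma})$. It follows that
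\[
\nabla_r\wt q=q_r+(n\cdot\omega)q_t=O(t^{-3/2}),\qquad\wt q=q_\infty(y,\omega)+O(t^{-1/2}).
\]
By \eqref{scat} and \eqref{JW}, $W_\infty=-\eps A(q_\infty,\omega)$, and
\[
\pa_t\wt q=Jq_t\longrightarrow\tfrac12A_1(q_\infty,\omega)Be^{\la\delta/\eps}
\]
locally uniformly in $y$. Thus $\pa_y[\Phi(q_\infty,\omega)]=-Be^{\la\delta/\eps}$. For $y\le4$ we have $\Phi(q_\infty,\omega)=T_0-y$. This proves \eqref{idA}. Finally, $Be^{\la\delta/\eps}\to1$ as $y\to\infty$, so $y\mapsto\wh q$ is a diffeomorphism of $\R$.
\end{proof}

\subsection{Undoing the change of variables}\label{S54}
We use Lagrange's inversion formula with an integral remainder. Let $k$ be a function such that $t\mapsto t+\theta k(t,x)$ is a diffeomorphism for $0\le\theta\le1$. For any $f$, define $f^\theta$ by $f^\theta(t+\theta k,x)=f(t,x)$. Then $\pa_\theta f^\theta=-k^\theta\pa_tf^\theta$, and consequently
\begin{equation}\label{lagid}
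\pa_\theta\big((k^\theta)^j\pa_tf^\theta\big)=-\pa_t\big((k^\theta)^{j+1}\pa_tf^\theta\big).
\end{equation}
Set $L_0(k,f)=f$ and $L_j(k,f)=\frac{(-1)^j}{j!}\pa_t^{j-1}(k^jf_t)$ for $j\ge1$. Taylor's formula in $\theta$ gives
\begin{equation}\label{lag}
f^1=\sum_{j<n}L_j(k,f)+\frac{(-1)^n}{(n-1)!}\int_0^1(1-\theta)^{n-1}\pa_t^{n-1}\big((k^\theta)^n\pa_tf^\theta\big)\,d\theta.
\end{equation}

Now take $k=\bar h$, so that $\phi^1=u$ for $t\ge1$. To get the sharp power of $t$, we express the terms through $w$. Let $U_\theta=(\phi-(1-\theta)\bar hw)^\theta$. Since $\phi_t=(1+\bar h_t)w$, we find
\[
\pa_tU_\theta=w^\theta-(1-\theta)\bar h^\theta\pa_tw^\theta,\qquad\pa_\theta U_\theta=(1-\theta)(\bar h^\theta)^2\pa_tw^\theta.
\]
We integrate in $\theta$, and integrate by parts using \eqref{lagid}. For $n\ge2$ this yields
\begin{equation}\label{lagu}
u=\sum_{1\le j<n}\psi_j+\frac{(-1)^n}{(n-1)!}\int_0^1(1-\theta)^{n-1}\pa_t^{n-2}\big((\bar h^\theta)^n\pa_tw^\theta\big)\,d\theta,
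\end{equation}
where, by Proposition \ref{P:global},
\begin{equation}\label{psij}
\begin{aligned}
\psi_1&=\phi-\bar hw\in\cA(\Sigma_1,\Sigma_1),\\
\psi_j&=\tfrac{(-1)^j}{j!}\pa_t^{j-2}(\bar h^jw_t)\in\cA(j-1+\Sigma_j,\Sigma_{j+1}),\qquad j\ge2.
\end{aligned}
\end{equation}
The top of $\psi_j$ in $a$ is $j\la_+-1$. Set
\[
\varpi_j=t^{-1}y^{\la_+}(t^{\la_+}/y)^j\sim e^{(j\la_+-1)a}y^{z_{j+1}}.
\]

Proposition \ref{P:global} also gives $\bar h=\wt O(t^{\la_+})$ and $w=\wt O(t^{-1}y^{-1+\la_+})$. Choose $M_0\ge1$ so that $|\bar h|+y|\bar h_t|\le t^{\la_+}(\ln t)^{M_0-1}$ in $\cC$ for large $t$. At a point of $\cD$ with $t$ large, the inverse of $t\mapsto t+\theta\bar h$ changes $y$ and $t$ by at most a factor $2$. At the preimage we have $1+\theta\bar h_t\ge\frac12$ and $\bar h/y=\wt O(1)$. By the chain rule, the map $f\mapsto f^\theta$ therefore preserves bounds $\wt O(t^\alpha y^\beta)$ in $\cD$. So the integral in \eqref{lagu} is $\wt O(\varpi_n)$ in $\cD$.

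In particular, $u\in\cP(\Sigma_1)$ as a function of $\ln t$ on each cone $\{r\le ct\}$ with $c<1$. Let $\cT$ be its distribution from Lemma \ref{L:spec}. Given $N$ and $\varphi$, choose $n>N$ with $z_{n+1}<\min\supp\varphi$. Then $u_\varphi=\sum_{j<n}\varphi(S)\psi_j$.

For $j\le N$, decompose $\psi_j$ with half-line orders far to the left. On $\Sigma$, the function $1-\varphi$ is supported in $(-\infty,z_{N+1}]$. Hence
\[
\psi_j-\varphi(S)\psi_j=\wt O(e^{(j\la_+-1)a}y^{z_{N+1}})=\wt O(\varpi_N).
\]
For $j>N$, both $\psi_j$ and $\varphi(S)\psi_j$ are $\wt O(\varpi_j)$, and $\varpi_j\le\varpi_N$ in $\cD$. This proves \eqref{main}. The uniqueness of $\cT$ follows from Lemma \ref{L:spec}, applied on each ray.\qed

\section{Consequences of Theorem \ref{T1}}\label{S6}

We prove Theorem \ref{T2} by comparing $u$ with the solution of the reduced problem, one band at a time. For Theorem \ref{T3}, we compute the first band in two ways. The higher bands are then detected through their most singular terms at the light cone.

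\subsection{Proof of Theorem \ref{T2}}
By \eqref{idA}, $\wh A$ is smooth. The function $k=-\wh q-y$ lies in $\cP(E)$. Applying \eqref{lag} to this $k$ and to $f=W_\infty$, we get
\begin{equation}\label{Aexp}
\eps\wh A(-y,\omega)+W_\infty(y,\omega)\in\cP(\Sigma_2).
\end{equation}
So $\wh A$ has a complete expansion.

Next, set $h^\flat=-T_0+\int_1^y(Br^\la-1)\,dy'$, with $x$ fixed in the integral. By \eqref{tay} and \eqref{inty}, $h^\flat\in\cP(E,E)$ on each set $\{a\ge a_1\}$ with $a_1>0$. The substitution $p=\wh q(y',\omega)$ in \eqref{defW} shows that
\[
\cW(t+h^\flat,x)=-W_\infty(y,\omega).
\]
We apply \eqref{lag} and estimate the remainder as in Section \ref{S54}. Along rays we obtain the expansions
\begin{equation}\label{two}
-\cW\sim\sum_{j\ge0}L_j(h^\flat,W_\infty),\qquad ru_t\sim\sum_{j\ge0}L_j(\bar h,W).
\end{equation}
In both series the $j$-th term lies in $\cP(j+\Sigma_j,\Sigma_{j+1})$. This gives the expansion of $\cW$.

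Let $k$ be separated, and let $\varphi$ equal $1$ near $\cI_k$ and $0$ near the other bands. Only the terms with $j<k$ in \eqref{two} contribute to $\cI_k$. For these terms and fixed $b$, \eqref{JW} gives
\[
L_j(\bar h,W)-L_j(h^\flat,W_\infty)=O(e^{(-1+k\la_+)a}a^M).
\]
Here $k\la_+<1$, and $r\pa_t$ commutes with $\varphi(S)$. By Lemma \ref{L:spec}(i), $r\pa_tu_k+\cW_k\to0$ as $r\to\infty$, locally uniformly in $y>0$. In the same sense, $Z^Iu_k\to0$ by \eqref{psij}.

Insert the expansion of $u$ into \eqref{qwe}, multiply by $t^2$, and take the part with exponents in $\cI_k$. This gives $\Box u_k=F_k$. As in \cite[Section 4]{Y3}, we now solve backward from time $t+T$:
\[
4\pi u_k(t,x)=\int_{\Sp}\big[u_k-T(\pa_t-\theta\cdot\pa_x)u_k\big](t+T,x+T\theta)\,dS_\theta-\int_{|x'|<T}F_k(t+|x'|,x+x')\frac{dx'}{|x'|}.
\]
At $(t+T,x+T\theta)$, the coordinate $y$ stays in a compact subset of $(0,\infty)$, while $r=T+O(1)$ and $\omega=\theta+O(1/T)$. So the first integrand equals $-2r\pa_tu_k+o(1)=2\cW_k+o(1)$. This proves \eqref{rec}.

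For $k=1$ we have $F_1=0$ and $\cW_1=-W_\infty^{(1)}(y,\omega)$, where $W_\infty^{(1)}$ is the contribution of $\cI_1$ to $W_\infty$. Thus
\begin{equation}\label{plane}
u_1(t,x)=-\frac1{2\pi}\int_{\Sp}W_\infty^{(1)}(t-x\cdot\theta,\theta)\,dS_\theta.
\end{equation}
By \eqref{Aexp}, $f=\eps\wh A(-y,\omega)+W_\infty^{(1)}$ lies in $\cP(\Sigma_2)$. A field $Z$ applied to $\int f(t-x\cdot\theta,\theta)\,dS_\theta$ gives an integral of the same form. The new integrand is a combination of $f$, $f_y$, $yf_y$ and $\Omega f$ with coefficients smooth in $\omega$; for rotations and boosts, one integrates by parts in $\theta$. Since
\[
\int_{\Sp}(t-x\cdot\theta)^{-2+2\la_+}dS_\theta\lesssim t^{-1}y^{-1+2\la_+}\le(ty)^{-1+\la_+},
\]
the estimate \eqref{yuimp} follows from \eqref{main} with $N=1$.\qed

\subsection{The first band}
From now on we assume the hypotheses of Theorem \ref{T3}. By \eqref{Wunif}, $|W-W_\infty|\le C\eps t^{-1/2}$ for $a\ge3$. As $\eps\to0$, $W/\eps$ converges locally uniformly for $t\ge T_0+1$ to $r\pa_tu_{\rm lin}$, where $u_{\rm lin}$ is the time translate of the free wave whose data are those of $u/\eps$. As $r\to\infty$, $r\pa_tu_{\rm lin}$ tends to $\pa_y\mathcal F(y,\omega)$. Here the Friedlander radiation field $\mathcal F$ is nonzero and has compact support. The zero set of $G$ is nowhere dense, so $G\pa_y\mathcal F$ takes both signs. Hence $\la_-<0<\la_+$ for small $\eps$.

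We next rederive the profile of \cite{LOY} in our notation:
\begin{equation}\label{loy}
u_1(t,x)=\frac1{2\pi}\int_{\Sp}\int_1^\infty\frac{(\la BW_\infty)(y',\theta)}{t-x\cdot\theta}\Big(\frac{t^2-r^2}{2(t-x\cdot\theta)}\Big)^{\la(y',\theta)}dy'dS_\theta.
\end{equation}
Let $r\le ct$ with $c<1$. There $u=\phi+O(t^{-2+\gamma})$ and $\phi=\cR\Box\phi$. In the variables $(y',r',\theta)$,
\[
\cR F(t,x)=-\frac1{4\pi}\int_1^y\int_{\Sp}\frac{r'^2F(y'+r',r'\theta)}{t-y'-x\cdot\theta}\,dS_\theta dy',\qquad r'=\frac{(t-y')^2-r^2}{2(t-y'-x\cdot\theta)}.
\]
By \eqref{src}, $|\Box\phi|\lesssim t^{-2+\gamma}y^{-2}$. So by \eqref{maj} the range $y'\ge\sqrt t$ contributes $O(t^{-3/2+\gamma})$. For $y'\le\sqrt t$ we have $r'\sim t$, and \eqref{ephi} and \eqref{JW} give
\[
r'^2\Box\phi=-2\la BW_\infty r'^{\,\la}+O(t^{-1+\gamma}),\qquad|\la BW_\infty|\lesssim y'^{-2+\gamma}.
\]
Thus $u$ differs from the right side of \eqref{loy} by $O(t^{-3/2+2\gamma})$. That right side has spectrum in $\cI_1$, so Lemma \ref{L:spec} gives \eqref{loy}.

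Let $\mathfrak m$ be the image of the finite signed measure $2^{-\la}\la BW_\infty\,dy\,dS_\theta$ under the map $(y,\theta)\mapsto(s,\theta)=(\la(y,\theta),\theta)$. Write $W_\infty^{(1)}=\lra{\mathfrak a(s,\omega),y^{s-1}}$. By \eqref{plane} and \eqref{loy}, as distributions in $s$ near $\Lambda$,
\begin{equation}\label{twoP}
2\pi\cT(s-1,\xi)=-\int_{\Sp}(1-\xi\cdot\theta)^{s-1}\mathfrak a(s,\theta)\,dS_\theta=(1-|\xi|^2)^s\int_{\Sp}(1-\xi\cdot\theta)^{-1-s}\,\mathfrak m(s,d\theta).
\end{equation}
Let $Y$ be a homogeneous harmonic polynomial of degree $\ell$. We apply $Y(\pa_\xi)$ at $\xi=0$, which annihilates all multiples of $|\xi|^2$. With $(s)_\ell=s(s+1)\cdots(s+\ell-1)$, we obtain
\begin{equation}\label{am}
2\pi\,Y(\pa_\xi)\cT(s-1,0)=-(1-s)_\ell\lra{\mathfrak a,Y}=(1+s)_\ell\lra{\mathfrak m,Y}.
\end{equation}

\begin{proof}[Proof of part a) of Theorem \ref{T3}]
Let $O$ be a small open interval that meets $\Lambda$. Suppose that $\cT(s-1,\xi)=0$ for $s\in O$ and $|\xi|\le c$. By \eqref{am}, $\mathfrak m=0$ on $O\times\Sp$. But $-G\mathfrak m$ is the image of the positive measure $2^{1-\la}\la^2B\,dy\,dS_\theta$, and $\la$ takes nonzero values in $O$. This is a contradiction. The formula for the upper limit now follows from Theorem \ref{T1} and Lemma \ref{L:spec}.
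\end{proof}

\subsection{The higher bands}
Set $\la_+(\omega)=\max_y\la(y,\omega)$. This is a continuous function with maximum $\la_+$. We need a direction in which both the growth of $h$ and the decay of $W_\infty$ are almost extremal.

\begin{lem}\label{L:dir}
For each small $\eta>0$ there are $\omega\in\Sp$ and $s\in\supp\mathfrak a(\cdot,\omega)$ such that $\la_+(\omega)>\la_+-2\eta$ and $s>\la_+-\eta$.
\end{lem}

\begin{proof}
By \eqref{am}, $\mathfrak a=-\Pi_s\mathfrak m$, where $\Pi_s$ multiplies spherical harmonics of degree $\ell$ by
\[
\frac{(1+s)_\ell}{(1-s)_\ell}=\frac{\Gamma(1-s)\Gamma(\ell+1+s)}{\Gamma(1+s)\Gamma(\ell+1-s)}>0.
\]
Up to a constant, $\Pi_s$ is the conformal fractional Laplacian on $\Sp$. It is an elliptic pseudodifferential operator of order $2s$, because the multiplier is an elliptic symbol in $\ell$; see \cite[Chapter XII]{Ta}.

Let $O=(\la_+-\eta,\la_++\eta)$ and $U=\{\omega:\la_+(\omega)>\la_+-2\eta\}$. If the lemma fails, then $\mathfrak a=0$ on $O\times U$. Disintegrate $\mathfrak m=\mathfrak m_s(d\theta)\,\sigma(ds)$, where $\sigma$ is the marginal of $|\mathfrak m|$. Then $\mathfrak m_s\ne0$ for $\sigma$-almost every $s$, and $\sigma(O)>0$ by the proof of part a). For almost every $s\in O$, the measure $\mathfrak m_s$ is supported in the compact set $\{\la_+(\omega)\ge\la_+-\eta\}\subset U$.

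Testing against a countable dense subset of $C_c^\infty(U)$, we find that $\Pi_s\mathfrak m_s=0$ in $U$ for almost every $s\in O$. By elliptic regularity, $\mathfrak m_s\in C_c^\infty(U)$. Hence $\lra{\Pi_s\mathfrak m_s,\mathfrak m_s}=0$. Since $\Pi_s$ is positive, $\mathfrak m_s=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of part b) of Theorem \ref{T3}]
By part a) we may assume that $k\ge2$. Take $\omega$ and $s$ from Lemma \ref{L:dir}, with $\eta$ small depending on $k$ and $\la_+$. We keep $\omega$ fixed, and set $f=\sum_{j<k}L_j(\bar h,W)$. By \eqref{two}, for every $a\ge3$ the spectrum of $f$ in $b$ lies in $\supp\cT\cup(-\infty,z_{k+1}]$.

Choose $y_1$ such that $|\la|\le\la_+/3$ for $y\ge y_1$, and set
\[
H(a+b)=\int_1^{y_1}B\,(v/2)^\la\,dy'=\int e^{z(a+b)}\,\nu(dz).
\]
Here $\nu$ is a positive measure, and $\max\supp\nu=\la_+(\omega)$. For fixed $y>y_1$, \eqref{JW} shows that $\bar h-H$ and all $\pa_t^i\bar h$ with $i\ge1$ are $O(r^{\la_+/2})$. Since $H=O(r^{\la_+})$, it follows that
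\[
f=\frac{(-1)^{k-1}}{(k-1)!}H(a+b)^{k-1}\,\pa_y^{k-1}W_\infty+O(e^{(k-3/2)\la_+a}).
\]
The joint distribution of the first term is a nonzero multiple of the image of
\[
\nu^{*(k-1)}\otimes\cT_{\pa_y^{k-1}W_\infty}
\]
under the bijection $(z,z')\mapsto(z,z+z')$. The support of the first factor contains $\alpha=(k-1)\la_+(\omega)$, because $\nu\ge0$. The support of the second contains $s-k$, because $\pa_y^{k-1}y^{s-1}$ is a nonzero multiple of $y^{s-k}$.

For small $\eta$ we have $\alpha>(k-\frac32)\la_+$. By Lemma \ref{L:spec}(i), the point $(\alpha,\alpha+s-k)$ then lies in the joint spectrum of $f$. Also $\alpha+s-k>z_{k+1}$, so Lemma \ref{L:spec}(ii) gives $\alpha+s-k\in\supp\cT$. Letting $\eta\to0$, we conclude that $z_k\in\supp\cT$. The statement about the remainder follows from Lemma \ref{L:spec}.
\end{proof}

\begin{proof}[Proof of part c) of Theorem \ref{T3}]
Choose $(y_0,\omega)$ with $\la(y_0,\omega)=\la_+$. Consider the curve $r\mapsto(r+y_0+\bar h,r\omega)$, with $\bar h$ evaluated at $(r+y_0,r\omega)$. By \eqref{JW}, $\bar h=\int_1^{y_0}Br^\la\,dy'+O(1)$. So for each $\eta>0$ the curve eventually lies in $\{t-r\ge t^{\la_+-\eta}\}$. Along it, $ru_t\to W_\infty(y_0,\omega)\ne0$.

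On the other hand, \eqref{plane} gives $\pa_tu_1=\wt O(t^{-1}y^{-1+\la_+})$. If \eqref{main} held along the curve for $N=1$ and $|I|\le1$, we would get
\[
|ru_t|\lesssim\big((t-r)^{-1+\la_+}+t^{\la_+}(t-r)^{-2+\la_+}\big)(\ln t)^M\longrightarrow0.
\]
This is a contradiction.
\end{proof}

\end{document}
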